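\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\oo}{\mathcal{O}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\mult}{mult}

\newtheorem{introthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Pluricanonical maps and coregularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the degree in which the log pluricanonical map of a pair becomes generically finite, in terms of the coefficients and the dimension of one stratum along which the log canonical divisor is big. The bound does not depend on the dimension of the pair.
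\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A variety of general type can be recovered, up to birational equivalence, from its pluricanonical forms. To use this fact in classification, one needs to know in which degree enough forms appear. The answer controls how small the volume can be, and it is the starting point of the boundedness of moduli.

Hacon and McKernan, Takayama, and Tsuji proved that this degree is bounded in terms of the dimension~\cite{HM06,Tak06,Tsu06}. Hacon, McKernan, and Xu extended the result to log canonical pairs whose coefficients satisfy the descending chain condition (DCC). They proved it in a single induction with the ascending chain condition (ACC) for log canonical thresholds~\cite{HMX14}. Birkar and Zhang treated generalized pairs~\cite{BZ16}. The dependence on the dimension $n$ is severe: examples of Koll\'ar (see~\cite{HMX13}) and of Esser, Totaro, and Wang~\cite{ETW23} show that the degree and the inverse of the volume can be doubly exponential in $n$.

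In~\cite{FMP22}, Figueroa, Moraga, and Peng discovered that in the ACC the dimension can be replaced by the \emph{coregularity}, that is, by the dimension of the minimal log canonical centers of a dlt modification. The same principle was then developed for indices and complements~\cite{FMM22,FFMP22}. Recently, building on the solution of the effective Iitaka fibration conjecture by OpenAI, Hu, Liu, and Shen bounded the degree of the Iitaka fibration in terms of the dimension of a stratum which dominates the Iitaka base~\cite[Corollary 1.2]{HLS26}. For a pair of general type, the only such stratum is the whole variety. This leaves open whether small strata control the other half of~\cite{HMX14}, which concerns pairs of general type.

We show that they do. A \emph{stratum} of a log canonical pair $(X,B)$ is either $X$ or a log canonical center at whose generic point the pair has simple normal crossings. A divisor is \emph{big along} $Z$ if $Z$ is not contained in its augmented base locus. Our main result is the following.

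\begin{introthm}\label{thm:main}
Let $c$ be a nonnegative integer and let $I\subset[0,1]$ be a set satisfying the DCC. There is a positive integer $m_0=m_0(c,I)$ with the following property. Let $(X,B)$ be a projective log canonical pair, of any dimension $n\geq 1$, such that:
\begin{enumerate}
\item the coefficients of $B$ belong to $I$; and
\item $K_X+B$ is big along some stratum of dimension at most $c$.
\end{enumerate}
Then the following statements hold:
\begin{enumerate}
\item[(i)] $|\lfloor m(K_X+B)\rfloor|$ defines a generically finite map for every $m\geq m_0$;
\item[(ii)] $\vol(K_X+B)\geq m_0^{-n}$; and
\item[(iii)] $|\lfloor m(K_X+B)\rfloor|$ defines a birational map for every $m\geq m_0n$.
\end{enumerate}
\end{introthm}

The theorem applies to every dlt pair of coregularity at most $c$ with $K_X+B$ ample and coefficients in $I$. For these pairs, a doubly exponential degree is replaced by a constant for generic finiteness, and by a linear function for birationality. Taking the stratum to be $X$ gives back the effective birationality of~\cite{HMX14}, which we use in dimension at most $c+1$.

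For standard coefficients $\{1-1/q\mid q\in\zz_{>0}\}\cup\{1\}$ and $c=0$, we find the optimal constants for log canonical models. They agree in every dimension with those of the modular curve $(\pp^1,\{\infty\}+\frac12\{0\}+\frac23\{1\})$.

\begin{introthm}\label{thm:six}
Let $(X,B)$ be a projective log canonical pair of dimension $n\geq1$ with standard coefficients. Assume that $K_X+B$ is ample and that $(X,B)$ has a zero-dimensional stratum. Then $|\lfloor m(K_X+B)\rfloor|$ defines a generically finite map for $m=6$ and for every $m\geq 8$. Moreover,
\[
\vol(K_X+B)\geq 6^{-n},
\]
and equality holds if and only if
\[
(X,B)\simeq\left(\pp^n,\ H_1+\dots+H_n+\tfrac12H_{n+1}+\tfrac23H_{n+2}\right)
\]
with $H_1,\dots,H_{n+2}$ hyperplanes in general position. For this pair, no other positive integer $m$ gives a generically finite map.
\end{introthm}

Sharp volume bounds for surfaces with a reduced boundary component go back to Koll\'ar~\cite{Kol94}. Surfaces whose reduced boundary contains a zero-dimensional non-klt center are studied by Liu and Shao~\cite{LS26}.

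Theorem~\ref{thm:main} rests on a new ascending chain condition. A divisor is \emph{pseudo-effective along} $Z$ if $Z$ is not contained in its diminished base locus. For a projective pair $(X,\Delta)$, an effective $\rr$-Cartier divisor $\Gamma$, and a subvariety $Z$, we set
\[
p_Z(X,\Delta;\Gamma):=\inf\{s\geq0\mid K_X+\Delta+s\Gamma\text{ is pseudo-effective along }Z\}.
\]

\begin{introthm}\label{thm:acc}
Let $c$ be a nonnegative integer and let $I,J\subset\rr_{\geq0}$ satisfy the DCC. Consider all the finite thresholds $t=p_Z(X,\Delta;\Gamma)$, in all dimensions, such that:
\begin{enumerate}
\item the coefficients of $\Delta$ belong to $I$ and those of $\Gamma$ belong to $J$;
\item $(X,\Delta+t\Gamma)$ is log canonical; and
\item $Z$ is a stratum of $(X,\Delta+t\Gamma)$ of dimension at most $c$.
\end{enumerate}
These thresholds satisfy the ACC.
\end{introthm}

This theorem contains the global ACC with bounded coregularity~\cite[Theorem 2]{FMP22}; see Remark~\ref{rem:global}. It also settles a corrected form of the last question of~\cite{FMP22}, which asks for the ACC for the usual pseudo-effective thresholds of bounded coregularity.

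These results stop short of replacing the dimension by the coregularity everywhere in~\cite{HMX14}. Our last theorem shows that such a replacement is impossible.

\begin{introthm}\label{thm:examples}
The following statements hold.
\begin{enumerate}
\item The usual pseudo-effective thresholds of coregularity zero do not satisfy the ACC, even for $I=J=\{1\}$.
\item For every even $n\geq2$, there is an $n$-dimensional dlt pair of coregularity zero, with $B$ reduced and $K_X+B$ ample and Cartier, such that $|m(K_X+B)|$ is not birational for $m\leq n/2$.
\item For every $n\geq2$, there is an $n$-dimensional log canonical pair of coregularity zero, with standard coefficients and $K_X+B$ ample, such that $h^0(\lfloor m(K_X+B)\rfloor)=1$ for $1\leq m\leq 2^{2^{n-1}}$.
\end{enumerate}
\end{introthm}

Thus, the linear growth in Theorem~\ref{thm:main}(iii) is optimal. A dlt modification of the pair in (3) shows that bigness along the stratum cannot be dropped, even if $K_X+B$ is big and semiample.

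\subsection*{On the techniques of the article}
Reducing a pseudo-effective threshold to a log Calabi--Yau pair by a minimal model program is an idea from~\cite{HMX14,DHP13}. The observation that coefficients can be followed through an unbounded number of adjunctions is taken from~\cite{FMP22}. Producing sections from isolated non-klt centers is the method of~\cite{HM06,Tak06,Tsu06}. Our additional ingredient is Lemma~\ref{lem:contraction}, a consequence of the vanishing theorem of Ambro and Fujino. It says that a log Fano contraction which is not an isomorphism along a stratum $Z$ must contract either $Z$ or a stratum of dimension $\dim Z+1$.

\subsection*{Sketch of the proof}
For Theorem~\ref{thm:acc}, we run a minimal model program slightly below the threshold and stop at the first contraction whose exceptional locus contains $Z$. This may be a flipping contraction, so the ambient variety need not be fibered. Lemma~\ref{lem:contraction} nevertheless gives a fibered stratum of dimension at most $c+1$, and we apply~\cite{HMX14} to its general fiber.

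For Theorem~\ref{thm:main}, we use Theorem~\ref{thm:acc} to lower, by a uniform factor, all the coefficients of the components of $B$ which do not contain $Z$. This keeps the divisor big along $Z$ and absorbs the error coming from rounding down. Since $Z$ is already a log canonical center, creating an isolated non-klt center on it has a cost that depends only on $\dim Z$. We get pluricanonical forms of bounded degree which give $\dim Z$ independent functions on $Z$. Repeating the argument for each stratum of dimension $\dim Z+1$ through $Z$ gives one more function for each normal direction.

\section{Preliminaries}

We work over $\mathbb{C}$. Divisors have real coefficients unless otherwise stated. We use the standard notions of singularities of pairs~\cite{Kol13}.

\subsection{Strata and positivity}
In this subsection, we fix the notation for strata and for positivity along them.

\begin{definition}\label{def:strata}
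Let $(X,B)$ be a log canonical pair and let $Z$ be a stratum of codimension $r$. Exactly $r$ prime components $D_1,\dots,D_r$ of $B$ contain $Z$. They have coefficient one, and they are smooth and transversal at the generic point of $Z$. We write $V_j$ for the component of $\bigcap_{i\neq j}D_i$ containing $Z$, an empty intersection being $X$. We call $V_1,\dots,V_r$ the \emph{edges} of $Z$. They are strata of dimension $\dim Z+1$.
\end{definition}

If $(X,B)$ is dlt, then every log canonical center is a stratum, it is normal, and adjunction induces a dlt pair on it~\cite[Theorems 4.16 and 4.19]{Kol13}.

\begin{definition}
Let $Z$ be a subvariety of a normal projective variety. An $\rr$-Cartier divisor $D$ is \emph{effective along} $Z$ if it is $\rr$-linearly equivalent to an effective divisor whose support does not contain $Z$. It is \emph{pseudo-effective along} $Z$ if $D+A$ is effective along $Z$ for every ample $A$. It is \emph{big along} $Z$ if $D-A$ is effective along $Z$ for some ample $A$.
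\end{definition}

The last two conditions are numerical and agree with those in the introduction~\cite{ELMNP06}. The classes which are pseudo-effective along $Z$ form a closed convex cone, whose interior consists of the classes which are big along $Z$. Let $\pi\colon W\to X$ be a projective birational morphism of normal varieties which is an isomorphism over the generic point of $Z$, and let $E$ be an effective exceptional $\rr$-Cartier divisor. Then $D$ is pseudo-effective, or big, along $Z$ if and only if $\pi^*D+E$ is. We keep the names $Z$, $D_i$, and $V_j$ for strict transforms.

\begin{lemma}\label{lem:resolution}
Let $Z$ be a stratum of a projective log canonical pair $(X,B)$. There is a projective log resolution $\pi\colon W\to X$, which is an isomorphism over the generic point of $Z$, such that every stratum of $(W,D_1+\dots+D_r)$ contains $Z$.
\end{lemma}

\begin{proof}
Start with a log resolution which is an isomorphism over the simple normal crossing locus. Among the strata of $(W,\sum D_i)$ which do not contain $Z$, choose a minimal one. It is disjoint from $Z$, because the intersections of the $D_i$ are smooth. Blowing it up preserves simple normal crossings and lowers the number of such strata. We conclude by induction.
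\end{proof}

Given such a resolution, we write $B_W$ for the sum of the strict transform of $B$ and the reduced exceptional divisor. The divisor $K_W+B_W-\pi^*(K_X+B)$ is effective and exceptional.

\subsection{Coefficients under adjunction}
For $I\subset\rr_{\geq0}$, let $\langle I\rangle$ be the set of finite sums of elements of $I$, including $0$. If $I$ satisfies the DCC, then so does $\langle I\rangle$. The next lemma is a version, with a parameter, of the computations in~\cite[\S2.2]{FMP22}.

\begin{lemma}\label{lem:adjunction}
Let $(Y,\Delta+s\Gamma)$ be a $\qq$-factorial dlt pair, with $s>0$. Assume that the coefficients of $\Delta$ belong to $I\ni1$ and that those of $\Gamma$ belong to $J$, where $I,J\subset\rr_{\geq0}$. Let $V$ be a stratum not contained in $\Supp\Gamma$. Write $(K_Y+\Delta)|_V=K_V+\Delta_V$ and $\Gamma_V=\Gamma|_V$. Then every coefficient of $\Delta_V+u\Gamma_V$, as a function of $u$, has the form
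\begin{equation}\label{eq:coeff}
\frac{q-1+f+ug}{q},\qquad q\in\zz_{>0},\quad f\in\langle I\rangle,\quad g\in\langle J\rangle.
\end{equation}
\end{lemma}

\begin{proof}
We reach $V$ by successive adjunctions to divisors, so it suffices to show that one adjunction preserves the form~\eqref{eq:coeff}. By~\cite[Corollary 3.10]{Sho92}, a new coefficient is
\[
\theta(u)=\frac{q-1+\theta_1(u)+\dots+\theta_\ell(u)}{q},
\]
where the $\theta_k(u)=(q_k-1+f_k+ug_k)/q_k$ are old coefficients, possibly repeated. Since the pair is dlt for $u=s$, we have $\sum\theta_k(s)\leq1$. If two of the $q_k$ are at least $2$, then these two terms are identically $\frac12$, the other terms vanish, and $\theta=1$. Otherwise, we may assume that $q_k=1$ for $k\geq2$, and
\[
\theta(u)=\frac{qq_1-1+(f_1+ug_1)+q_1\sum_{k\geq2}(f_k+ug_k)}{qq_1}.\qedhere
\]
\end{proof}

\subsection{Results in bounded dimension and vanishing}
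We recall the results on which the proofs depend, besides the minimal model program~\cite{BCHM10} and Nadel vanishing~\cite{Laz04}.

\begin{theorem}[{\cite[Theorems 1.3--1.5]{HMX14}}]\label{thm:hmx}
Let $d$ be a positive integer and let $\Lambda\subset[0,1]$ satisfy the DCC. There are a positive integer $m_1$ and a finite set $\Lambda_0$ such that the following hold for every log canonical pair $(F,\Theta)$ of dimension at most $d$ with coefficients in $\Lambda$.
\begin{enumerate}
\item If $F$ is projective and $K_F+\Theta$ is big, then $|\lfloor m_1(K_F+\Theta)\rfloor|$ is birational.
\item The coefficient of a component of $\Theta$ which contains a log canonical center belongs to $\Lambda_0$.
\item If $F$ is projective and $K_F+\Theta\equiv0$, then the coefficients of $\Theta$ belong to $\Lambda_0$.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite{Amb03}, \cite[Theorem 11.1]{Fuj11}}]\label{thm:vanishing}
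Let $(Y,\Theta)$ be a log canonical pair and let $g\colon Y\to T$ be a projective morphism with $-(K_Y+\Theta)$ ample over $T$. If $U$ is a reduced union of log canonical centers, then $R^ig_*\mathcal{I}_U=0$ for $i>0$.
\end{theorem}

\section{Thresholds along a stratum}

In this section, we prove Theorem~\ref{thm:acc}. We start by showing that a log Fano contraction is detected by a stratum and its edges.

\begin{lemma}\label{lem:contraction}
Let $(Y,\Theta)$ be a dlt pair. Let $g\colon Y\to T$ be a projective morphism with $g_*\oo_Y=\oo_T$ and $-(K_Y+\Theta)$ ample over $T$. Let $Z$ be a stratum. If $g$ is generically finite on $Z$ and on every edge of $Z$, then $g$ is an isomorphism near the generic point of $Z$.
\end{lemma}

\begin{proof}
This is clear if $Z=Y$. Otherwise, let $U=V_1\cup\dots\cup V_r$ be the union of the edges and let $z\in Z$ be a general point.

The union of the curves in $V_j$ contracted by $g$ is a proper closed subset of $V_j$. If it contained the divisor $Z\subset V_j$, then $Z$ would be one of its components, so $Z$ would be covered by contracted curves. This is excluded by assumption. Hence, $z$ is an isolated point of its fiber in $U$.

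The map $\oo_T\to g_*\oo_U$ is surjective by Theorem~\ref{thm:vanishing}, or trivially if $U=Y$. Thus, $g_*\oo_U=\oo_{g(U)}$, and the fibers of $U\to g(U)$ are connected. The fiber through $z$ is therefore $\{z\}$, and $U\to T$ is a closed immersion near $z$.

The tangent spaces of the edges span $T_zY$, so $T_zU=T_zY$. It follows that $g$ is unramified at $z$. Since $g$ has connected fibers, it is finite, hence an isomorphism, over a neighborhood of $g(z)$.
\end{proof}

\begin{proposition}\label{prop:reduction}
Let $t=p_Z(X,\Delta;\Gamma)$ be as in Theorem~\ref{thm:acc}. Assume that $1\in I$ and $Z\not\subset\Supp\Gamma$, and let $0<s<t$. Then there are a number $u_0\in[s,t]$ and a projective log canonical pair $(F,\Delta_F+u_0\Gamma_F)$ of dimension at most $c+1$, with $\Gamma_F\neq0$ effective, such that:
\begin{enumerate}
\item the coefficients of $\Delta_F+u\Gamma_F$ have the form~\eqref{eq:coeff}; and
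\item either $K_F+\Delta_F+u_0\Gamma_F\equiv0$, or $\Supp\Gamma_F$ contains a log canonical center of the pair.
\end{enumerate}
\end{proposition}

\begin{proof}
Pass to a log resolution which is an isomorphism over the generic point of $Z$, and add the reduced exceptional divisor to $\Delta$. This does not change $t$. So, we may assume that $(X,\Delta+t\Gamma)$ is log smooth. Put $\Theta=\Delta+s\Gamma$ and run a $(K_X+\Theta)$-MMP with scaling of an ample divisor $A$.

We claim that the exceptional locus of some extremal contraction of this program contains $Z$. Here, the exceptional locus of a Mori fiber space is the whole variety. Suppose not, and let $\lambda>0$ be small. The divisor $\Theta+\lambda A$ is $\rr$-linearly equivalent to a big klt boundary. By~\cite[Corollaries 1.4.2 and 3.9.2]{BCHM10}, finitely many steps of the program lead to a model on which $K_X+\Theta+\lambda A$ becomes semiample, and these steps are nonpositive for this divisor. They are isomorphisms at the generic point of $Z$, so $K_X+\Theta+\lambda A$ is effective along $Z$. As $\lambda$ is arbitrary, this contradicts $s<t$.

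Let $g\colon Y\to T$ be the first such contraction, and let $R$ be its extremal ray. The pair $(Y,\Delta_Y+s\Gamma_Y)$ is $\qq$-factorial and dlt. The map $X\dashrightarrow Y$ is an isomorphism at the generic point of $Z$. By Lemma~\ref{lem:contraction}, there is a stratum $V\supseteq Z$ of dimension at most $c+1$ which is covered by curves in $R$.

For every $\epsilon>0$, the divisor $K_X+\Delta+t\Gamma+\epsilon A$ is effective along $Z$. Its push-forward to $Y$ is then effective along $V$, so it is nonnegative on $R$. Letting $\epsilon\to0$, we get
\[
(K_Y+\Delta_Y+s\Gamma_Y)\cdot R<0\leq(K_Y+\Delta_Y+t\Gamma_Y)\cdot R.
\]
Hence, $\Gamma_Y\cdot R>0$, and $K_Y+\Delta_Y+t'\Gamma_Y$ is trivial on $R$ for some $t'\in(s,t]$.

Let $F$ be a general fiber of the Stein factorization of $V\to T$. Define $\Delta_F$ and $\Gamma_F$ by adjunction to $V$ and restriction to $F$. Then $(F,\Delta_F+s\Gamma_F)$ is log canonical, $\Gamma_F$ is effective and ample, and $K_F+\Delta_F+t'\Gamma_F\equiv0$. Condition (1) follows from Lemma~\ref{lem:adjunction}. Condition (2) holds for $u_0=\min\{t',\operatorname{lct}(F,\Delta_F;\Gamma_F)\}$.
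\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:acc}]
We may assume that $1\in I$. If $Z\subset\Supp\Gamma$, then some component of $\Gamma$ has coefficient one in $\Delta+t\Gamma$. In this case, $t=(1-i)/j$ with $i\in I\cup\{0\}$ and $0\neq j\in J$. The nonnegative numbers of this form satisfy the ACC.

Suppose that $0<t_1<t_2<\cdots$ are thresholds with $Z\not\subset\Supp\Gamma$. For $k\geq2$, apply Proposition~\ref{prop:reduction} with $t=t_k$ and $s=t_{k-1}$. We obtain numbers $u_k\in[t_{k-1},t_k]$ and log canonical pairs of dimension at most $c+1$. Passing to a subsequence, we may assume that $(u_k)$ is strictly increasing. By~\eqref{eq:coeff}, the coefficients of all these pairs lie in a single set satisfying the DCC. By Theorem~\ref{thm:hmx}(2) and (3), after passing to a subsequence, there is a number $\theta\leq1$ such that
\[
\frac{q_k-1+f_k+u_kg_k}{q_k}=\theta,\qquad f_k\in\langle I\rangle,\quad 0\neq g_k\in\langle J\rangle.
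\]
Thus, $0<f_k+u_kg_k=1-q_k(1-\theta)$. Either $\theta=1$ or the $q_k$ are bounded, so $f_k+u_kg_k$ takes finitely many values. On the other hand, along a subsequence on which $f_k$ and $g_k$ are nondecreasing, it is strictly increasing. This is a contradiction.
\end{proof}

\begin{remark}\label{rem:global}
Let $(X,B)$ be a $\qq$-factorial projective dlt pair with $K_X+B\equiv0$ and a stratum $Z$ of dimension at most $c$. If a component $G$ of $B$ has coefficient $t$, then $t=p_Z(X,B-tG;G)$. Hence, if the coefficients lie in a fixed DCC set, Theorem~\ref{thm:acc} places them in a finite set. This is~\cite[Theorem 2]{FMP22}.
\end{remark}

\begin{corollary}\label{cor:gap}
Let $c\geq0$ and let $I\subset[0,1]$ satisfy the DCC. There is $\tau\in(0,\frac12)$ with the following property. Let $(W,B)$ be a projective log smooth pair with coefficients in $I$. Assume that $K_W+B$ is big along a stratum $Z$ of dimension at most $c$. Write $B=S+\Gamma$, where $S$ is the sum of the components containing $Z$. Then $K_W+S+(1-\tau)\Gamma$ is big along $Z$.
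\end{corollary}

\begin{proof}
Bigness along $Z$ is an open condition, so $p_Z(W,S;\Gamma)<1$. By Theorem~\ref{thm:acc}, this threshold is at most $1-2\tau$ for some $\tau=\tau(c,I)\in(0,\frac12)$. The divisor $K_W+S+(1-2\tau)\Gamma$ is then pseudo-effective along $Z$. Its average with $K_W+B$ is big along $Z$.
\end{proof}

\section{Proof of the theorems}

In subsection~\ref{ss:sections}, we construct pluricanonical forms of bounded degree along a stratum. In subsection~\ref{ss:main}, we prove Theorem~\ref{thm:main}. In subsection~\ref{ss:six}, we prove Theorem~\ref{thm:six}.

\subsection{Sections along a stratum}\label{ss:sections}

\begin{proposition}\label{prop:sections}
Let $c\geq0$ and let $I\subset[0,1]$ satisfy the DCC. There is an integer $m_2=m_2(c,I)$ with the following property. Let $(X,B)$ be a projective log canonical pair with coefficients in $I$. Assume that $K_X+B$ is big along a stratum $Z$ of dimension $d\leq c$. Let $D\leq\lfloor B\rfloor$ be a reduced divisor, possibly zero, whose support does not contain $Z$. Then, for $m\geq m_2$ and $x\in Z$ general, the restriction map
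\[
H^0\bigl(X,\lfloor m(K_X+B)\rfloor-D\bigr)\longrightarrow\oo_{Z,x}/\mathfrak{m}_x^2,
\]
defined by a local trivialization, is surjective.
\end{proposition}

\begin{proof}
We may assume that $1\in I$. Let $(W,B_W)$ be given by Lemma~\ref{lem:resolution}. Sections on $W$ push forward to sections on $X$, so it suffices to work on $W$. Write $B_W=S+\Gamma$ with $S=D_1+\dots+D_r$. Let $\tau$ be given by Corollary~\ref{cor:gap}, and put $B'=S+(1-\tau)\Gamma$. Then
\[
K_W+B'\sim_\rr A+E,
\]
where $A$ is ample, $E\geq0$, and $Z\not\subset\Supp E$.\\

\noindent\textit{Step 1:} We pass to the ample model of $K_W+B'$.\\

Every log canonical center of $(W,B')$ contains $Z$, so none of them lies in $\Supp E$. Hence, $(W,B'+\epsilon E)$ is dlt for small $\epsilon>0$. For $0<\delta\ll\epsilon$, we have
\[
(1+\epsilon)(K_W+B')\sim_\rr K_W+(B'-\delta S+\epsilon E)+(\epsilon A+\delta S).
\]
The first bracket on the right is a klt boundary and the second one is ample. By~\cite{BCHM10}, a $(K_W+B')$-MMP with scaling ends with a $\qq$-factorial dlt pair $(Y,B'_Y)$ such that $K_Y+B'_Y$ is semiample. Write $K_Y+B'_Y\sim_\rr h^*L$, where $h\colon Y\to X'$ is a birational contraction and $L$ is ample. The maps from $W$ to $Y$ and to $X'$ are isomorphisms outside the augmented base locus of $K_W+B'$. In particular, they are isomorphisms at the generic point of $Z$. Let $Z_Y$ and $Z'$ be the images of $Z$.

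Assume that $d>0$. Adjunction gives a dlt pair of general type on $Z_Y$, whose log canonical divisor is the pull-back of $L|_{Z'}$. By Lemma~\ref{lem:adjunction}, its coefficients lie in a DCC set depending only on $I$ and $\tau$. Let $m_1=m_1(c,I)$ be given by Theorem~\ref{thm:hmx}(1). Let $x\in Z'$ be general and let $C\subset Z'$ be a curve through $x$. Some member of the birational linear system passes through $x$ and does not contain $C$. Therefore,
\begin{equation}\label{eq:seshadri}
L\cdot C\geq\frac{\mult_xC}{m_1}.
\end{equation}
If $d=0$, this condition is empty, and for $c=0$ we take $m_1=1$. From now on, $x$ also lies outside $\Supp(\Gamma+E)$, and $W\dashrightarrow X'$ is an isomorphism near $x$.\\

\noindent\textit{Step 2:} We construct a divisor of bounded degree which is singular at $x$.\\

Choose a $\qq$-Cartier $\qq$-divisor $H$ on $X'$ such that $H-L$ and $2L-H$ are ample. If $d>0$, the Seshadri constant of $H|_{Z'}$ at $x$ is greater than $1/m_1$ by~\eqref{eq:seshadri}. By~\cite[Theorem 5.1.17]{Laz04} and Serre's theorems, for $s$ large and divisible:
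\begin{itemize}
\item the Cartier divisor $sm_1H|_{Z'}$ separates $s$-jets at $x$;
\item its sections lift to $X'$; and
\item $\mathcal{I}_{Z'}(sm_1H)$ is globally generated.
\end{itemize}
Consider the sections of $sm_1H$ lying in the ideal $\mathfrak{a}=\mathfrak{m}_x^s+\mathcal{I}_{Z'}$. By these three properties and Nakayama's lemma, they generate $\mathfrak{a}$ near $x$. In particular, $x$ is an isolated base point. Take $N\gg0$ general members $H_1,\dots,H_N$ of this linear system, and put
\[
\Xi'=\frac{d+2}{sN}(H_1+\dots+H_N)\equiv(d+2)m_1H.
\]
Let $\lambda=2(c+2)m_1$. Then $\lambda L-\Xi'$ is ample, so it is equivalent to an effective divisor missing $x$. On a common resolution, the pull-back of $K_W+B'$ is equivalent to the pull-back of $L$ plus an effective divisor missing $x$. Hence, there is an effective divisor
\[
\Xi\equiv\lambda(K_W+B')
\]
on $W$ which agrees with $\Xi'$ near $x$.

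By Bertini's theorem, $(W,(1-\eta)S+\Xi)$ is klt on a punctured neighborhood of $x$ for every $\eta\in(0,1)$. Choose local coordinates $y_1,\dots,y_d,x_1,\dots,x_r$ at $x$ with $D_i=\{x_i=0\}$. Let $v$ be the monomial valuation with $v(y_i)=1$ and $v(x_i)=s$. Its log discrepancy over $W$ is $d+rs$. Since $v(\mathfrak{a})=s$, we have $v(\Xi)\geq d+2$.\\

\noindent\textit{Step 3:} We lift sections.\\

Put $M=\lfloor m(K_W+B_W)\rfloor-D$. Then
\begin{equation}\label{eq:round}
M-K_W=S+\Theta+(m-1)(K_W+B'),
\end{equation}
where
\[
\Theta=(\Gamma-D)+\bigl((m-1)\tau\Gamma-\{mB_W\}\bigr).
\]
Let $b$ be the smallest positive element of $I$. Choose $m_2$ with $(m_2-1)\tau b\geq1$ and $m_2-1>\lambda$. This integer depends only on $c$ and $I$. For $m\geq m_2$, the divisor $\Theta$ is effective and supported on $\Gamma$. For small $\eta>0$, set
\[
\Psi=(1-\eta)S+\Theta+\Xi+(m-1-\lambda)E.
\]
The class of $M-K_W-\Psi$ is that of $\eta S+(m-1-\lambda)A$, which is ample. By Nadel vanishing, $H^1(W,\oo_W(M)\otimes\mathcal{J}(\Psi))=0$.

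Near $x$, we have $\Psi=(1-\eta)S+\Xi$. Thus, $\mathcal{J}(\Psi)$ is trivial on a punctured neighborhood of $x$, and $H^0(W,M)$ surjects onto $\oo_{W,x}/\mathcal{J}(\Psi)_x$. Every $\phi\in\mathcal{J}(\Psi)_x$ satisfies
\[
v(\phi)>v(\Psi)-(d+rs)\geq2-\eta rs>1,
\]
provided that $\eta$ is small. Hence, $\phi|_Z\in\mathfrak{m}_x^2$. This proves the proposition.
\end{proof}

\subsection{Pluricanonical maps}\label{ss:main}
In this subsection, we combine the sections coming from a stratum and from its edges.

\begin{lemma}\label{lem:independent}
Keep the notation of Definition~\ref{def:strata}, and let $d=\dim Z$. Let $\psi_1,\dots,\psi_d,\phi_1,\dots,\phi_r$ be rational functions on $X$ which are regular at the generic point of $Z$. Assume that the $\psi_i$ are algebraically independent on $Z$, and that each $\phi_j$ vanishes on $D_j$ but not identically on $V_j$. Then these $d+r$ functions are algebraically independent.
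\end{lemma}

\begin{proof}
Let $Z_j$ be the component of $\bigcap_{i>j}D_i$ containing $Z$, so that $Z_0=Z$ and $Z_r=X$. We show by induction that the $\psi_i$ and $\phi_1,\dots,\phi_j$ are algebraically independent on $Z_j$. Since $V_j\subseteq Z_j$, the function $\phi_j$ is nonzero on $Z_j$. So, if there is a polynomial relation on $Z_j$, then there is one not divisible by the last variable. Its restriction to $Z_{j-1}\subseteq D_j$ is a nontrivial relation among the other functions, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $Z$ be the given stratum. The divisor $K_X+B$ is also big along each edge $V_j$, since $V_j\supset Z$. Let $m\geq m_2(c+1,I)$.

Applying Proposition~\ref{prop:sections} to $Z$ with $D=0$, we get sections $\sigma_0,\rho_1,\dots,\rho_d$ of $\lfloor m(K_X+B)\rfloor$ such that $\sigma_0$ is nonzero on $Z$ and the $\rho_i/\sigma_0$ restrict to local coordinates at a general point of $Z$. Applying it to $V_j$ with $D=D_j$, we get a section $\sigma_j$ which vanishes on $D_j$ but not on $V_j$. By Lemma~\ref{lem:independent}, the $n$ functions $\rho_i/\sigma_0$ and $\sigma_j/\sigma_0$ are algebraically independent. This proves (i).

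On a resolution, the moving part of a generically finite linear system is a big and base point free Cartier divisor. Its volume is at least one. This proves (ii).

For (iii), we use the notation of the proof of Proposition~\ref{prop:sections}, with $D=0$. By (i), applied to $(W,B')$, there is $m'=m'(c,I)$ such that $|\lfloor m'(K_W+B')\rfloor|$ is generically finite. Let $U\subset W$ be a dense open set, disjoint from $\Supp(B_W+E)$, on which this system is base point free and quasi-finite. Let $x,y\in U$ be distinct points.

Take $N>n$ general members of the system through $x$ and $N$ general members through $y$, each with coefficient $n/N$. Add the divisor $2n\{m'B'\}$. The result is an effective divisor $\Xi\equiv2nm'(K_W+B')$. It has multiplicity at least $n$ at $x$ and at $y$, and it is klt on the complement of a finite set in $U$. Assume that $m\geq m_2(c,I)$ and $m-1>2nm'$, and put
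\[
\Psi=S+\Theta+\Xi+(m-1-2nm')E.
\]
By~\eqref{eq:round}, the divisor $M-K_W-\Psi$ is ample. The points $x$ and $y$ are isolated in the cosupport of $\mathcal{J}(\Psi)$. By Nadel vanishing, $|M|$ separates $x$ and $y$. Hence, $|M|$ is birational. Enlarging $m_0$ gives (iii).
\end{proof}

\subsection{Coregularity zero}\label{ss:six}
When the stratum is a point, the edges are curves and we can compute directly.

\begin{proof}[Proof of Theorem~\ref{thm:six}]
Let $z$ be the stratum and put $L=K_X+B$. Let $\pi\colon W\to X$ be given by Lemma~\ref{lem:resolution}. Write $\pi^*L=K_W+B^c$ and $S=D_1+\dots+D_n$. For $m\geq2$, put
\[
M=K_W+S+\lceil(m-1)\pi^*L\rceil=K_W+S+\Phi+(m-1)\pi^*L.
\]
The divisor $\Phi$ has coefficients in $[0,1)$, it has no component in common with $S$, and $S+\Phi$ has simple normal crossing support. For $b=1-1/q$, we have $\lceil(m-1)b\rceil=\lfloor mb\rfloor$. Hence, $\pi_*M\leq\lfloor mL\rfloor$, and it suffices to construct sections of $M$.

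Every stratum $P$ of $(W,S)$ contains $z$, so $\pi^*L|_P$ is nef and big. Let $S'$ be a sum of components of $S$ not containing $P$. An integral divisor on $P$ which is equivalent to $K_P+(S'+\Phi+(m-1)\pi^*L)|_P$ has no higher cohomology. This follows from Kawamata--Viehweg vanishing, by induction on the number of components of $S'$. Restricting to one component of $S$ at a time, we conclude that the maps
\[
H^0(W,M)\to H^0(z,M|_z)\quad\text{and}\quad H^0(W,M-D_j)\to H^0(V_j,(M-D_j)|_{V_j})
\]
are surjective. By Lemma~\ref{lem:independent}, the system $|M|$ is generically finite as soon as the last group is nonzero for every $j$.

Let $V=V_j$, and write $\pi^*L|_V=K_V+B_V$ by adjunction. The different $B_V$ can also be computed on a $\qq$-factorial dlt modification of $(X,B)$ which is an isomorphism near $z$. By Lemma~\ref{lem:adjunction}, it is a boundary with standard coefficients. It has coefficient one at $z$. By transversality,
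\[
(M-D_j)|_V\sim K_V+\lceil(m-1)(K_V+B_V)\rceil.
\]
By Riemann--Roch, this divisor has a section if the round-up has degree at least two.

The degree of $K_V+B_V$ is positive. It is at least $\frac14$, unless $V\simeq\pp^1$ and $B_V$ has coefficients $1,\frac12,\frac23$, in which case it is $\frac16$. Thus, the round-up has degree greater than one for all $m\geq8$. The same holds for $m=6$ outside the exceptional case. In the exceptional case, for $m=6$, the degree is $-10+5+3+4=2$. This proves the first statement. The case $m=6$ gives $(6L)^n\geq1$.

Assume that $(6L)^n=1$. On a resolution $p$ of $|\lfloor6L\rfloor|$, write $p^*(6L)=H+F$, where $H$ is the moving part and $F\geq0$. Then $1\leq H^n\leq(6L)^n=1$. Subtracting a nonzero effective divisor from a nef and big divisor strictly decreases the volume~\cite[Theorem A]{FKL16}. So, $F=0$. Hence, $|6L|$ defines a finite birational morphism onto a variety of degree one. That is, $X\simeq\pp^n$ and $\deg B=n+\frac76$.

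The $D_i$ contribute an integer at least $n$ to this degree, and every other nonzero coefficient is standard. The only possibility is that the $D_i$ are hyperplanes and the rest of $B$ is $\frac12H_{n+1}+\frac23H_{n+2}$, for two hyperplanes which miss $z$. Choose coordinates with $D_i=\{x_i=0\}$, $H_{n+1}=\{x_0=0\}$, and $H_{n+2}=\{x_0+\sum\alpha_ix_i=0\}$. If $\alpha_j=0$, then the different on $V_j$ has a coefficient $\frac76$, which is impossible. So, the hyperplanes are in general position.

Conversely, this pair satisfies the assumptions and has $\deg L=\frac16$. The degree of $\lfloor mL\rfloor$ is $\lfloor m/2\rfloor+\lfloor2m/3\rfloor-m$. It is nonpositive for $m\in\{1,2,3,4,5,7\}$.
\end{proof}

\section{Examples and Questions}

The three examples in this section prove the three parts of Theorem~\ref{thm:examples}. In the first one, the strata lie in the diminished base locus.

\begin{example}
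Let $n\geq2$ and let $H\subset\pp^n$ be a smooth hypersurface of degree $n+2$, as in~\cite[\S5]{FMP22}. Blow up a point outside $H$, with exceptional divisor $E_1$. For $k=1,\dots,n-1$, blow up a hyperplane of $E_1\cap\dots\cap E_k\simeq\pp^{n-k}$, with exceptional divisor $E_{k+1}$. Let $\pi\colon X\to\pp^n$ be the composition. Put $\Delta=E_1+\dots+E_n$ and $\Gamma=\pi^*H$.

For $0\leq t<1$, the pair $(X,\Delta+t\Gamma)$ is log smooth and its dual complex is a simplex of dimension $n-1$. So, it has coregularity zero. The divisor $K_X+\Delta+t\Gamma-\pi^*(K_{\pp^n}+tH)$ is effective and exceptional. Hence, the usual pseudo-effective threshold is $(n+1)/(n+2)$. These numbers are strictly increasing.
\end{example}

The second example separates generic finiteness from birationality.

\begin{example}
Let $n=2k-2\geq2$. Let $\ell_1,\dots,\ell_{2k}$ be general linear forms on $\pp^n$, and let $h$ be a general form of degree $k$. Consider
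\[
X=\{y(y+h)=\ell_1\cdots\ell_{2k}\}\subset\pp(1^{n+1},k),\qquad B=X\cap\{y=0\}.
\]
The variety $X$ misses the singular point of the ambient space, and it is smooth away from $B$. Along $B\cap\{h\neq0\}$, the pair has simple normal crossings. Along $B\cap\{h=0\}$, it has the local form
\[
(\{yy'=\ell_1\cdots\ell_a\},\{y=0\}).
\]
This is a toric pair, and none of its log canonical centers lies in $\{y'=0\}$. Hence, $(X,B)$ is dlt. Its minimal log canonical centers are the points where $y$ and $n$ of the $\ell_i$ vanish.

By adjunction, $K_X+B\sim\oo_X(2k-n-1)=\oo_X(1)$. For $m<k$, the sections of $\oo_X(m)$ do not involve $y$. So, for $m\leq n/2$, the map given by $|m(K_X+B)|$ factors through the double cover $X\to\pp^n$.
\end{example}

In the third example, all the proper strata of a dlt modification are contracted to one point. The weights come from Sylvester's sequence, as in the examples of Koll\'ar and of~\cite{ETW23}. The singularity is a higher-dimensional hypersurface cusp of the kind studied by Tsuchihashi; for $n=2$ it is the cusp $T_{2,3,7}$.

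\begin{example}
Let $a_1=2$ and $a_{i+1}=a_1\cdots a_i+1$. Let $n\geq2$, $e=a_1\cdots a_{n+1}$, and $w_i=e/a_i$. Then $1+\sum_{i=1}^{n+1}w_i=e$. Consider
\[
X=\{x_1^{a_1}+\dots+x_{n+1}^{a_{n+1}}+x_0x_1\cdots x_{n+1}=0\}\subset\pp(1,w_1,\dots,w_{n+1}),
\]
with $B=\frac12(X\cap\{x_0=0\})$. The hypersurface is well formed. Along $\{x_0=0\}$, both $X$ and $\Supp B$ are quasi-smooth. In the chart $x_0=1$, let $f$ be the equation and let $\mu=x_1\cdots x_{n+1}$. At a singular point, $a_ix_i^{a_i}=-\mu$ for every $i$, so $0=f=\mu/e$. Hence, the origin $o$ is the only singular point of this chart. The variety $X$ is normal, and $(X,B)$ is klt away from $o$.

The exponents of $f$ are affinely independent, so $f$ is Newton nondegenerate. A regular subdivision of its dual fan gives a log resolution of $(\mathbb{A}^{n+1},X)$. The toric divisor with weight $v=(v_1,\dots,v_{n+1})$ has log discrepancy $\sum v_i-v(f)$. This number is nonnegative, because $\mu$ is a monomial of $f$. So, $X$ is log canonical by adjunction. The log discrepancy vanishes on the $n$-dimensional cone
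\[
\Bigl\{v\ \Bigm|\ a_1v_1=\sum_iv_i\leq a_jv_j\text{ for all }j\Bigr\},
\]
which is dual to the edge $x_1^{a_1}+\mu$ of the Newton polyhedron. An $n$-dimensional cone of the subdivision inside it corresponds to a curve which meets the strict transform of $X$ transversally. Thus, $n$ log canonical places of $X$ meet at a point of a log resolution. All the minimal strata over $o$ of a dlt modification have the same dimension~\cite[Theorem 4.40]{Kol13}. So, $(X,B)$ has coregularity zero.

By adjunction, $K_X\sim0$. Hence, $K_X+B$ is ample and $\lfloor m(K_X+B)\rfloor\sim\oo_X(\lfloor m/2\rfloor)$. The smallest $w_i$ is $a_1\cdots a_n\geq2^{2^{n-1}}$. In lower degrees, the only monomial is a power of $x_0$. This proves Theorem~\ref{thm:examples}(3). Moreover, $\vol(K_X+B)=2^{-n}e^{1-n}$, so all three conclusions of Theorem~\ref{thm:main} fail for this sequence of pairs.
\end{example}

Theorem~\ref{thm:six} suggests the optimal constant for every coregularity. On $\pp^n$, take $n+2$ general hyperplanes. Give $n-c$ of them coefficient one, and give the others the coefficients $1-1/a_1,\dots,1-1/a_{c+2}$. The resulting pair has coregularity $c$ and volume $(a_1\cdots a_{c+2})^{-n}$.

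\begin{question}
Let $(X,B)$ be a projective dlt pair of dimension $n\geq c$, with standard coefficients, $K_X+B$ ample, and a stratum of dimension at most $c$. Is $\vol(K_X+B)\geq(a_1\cdots a_{c+2})^{-n}$?
\end{question}

The case $c=0$ is Theorem~\ref{thm:six}, and the case $c=n$ is Koll\'ar's conjecture on the minimal volume. Finally, the pairs in the last example do have nonzero pluricanonical forms in low degree. This leaves room for a statement with no bigness assumption.

\begin{question}
Let $(X,B)$ be a projective log canonical pair of coregularity at most $c$, with $K_X+B$ nef and coefficients in a DCC set $I\subset\qq$. Is $h^0(\lfloor m(K_X+B)\rfloor)\neq0$ for some $m>0$ depending only on $c$ and $I$?
\end{question}

\end{document}
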